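# Ballistic and anomalous heat transport by long waves in an icosahedral quasicrystal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study scalar waves in a three-dimensional medium whose mass density is an icosahedral quasicrystal. For the Ammann–Kramer–Neri structure we prove that modes of frequency $\omega$ stay ballistic up to times $\omega^{-5+\eta}$, which is beyond the Rayleigh time. For a class of structures containing this one, we prove that at much longer times all but a fraction $\omega^\gamma$ of the ballistic weight disappears, for any $\gamma<1$, at least as fast as a power of time. The low-temperature thermal conductivity therefore has its Debye value for lifetimes $\tau\le T^{-5+\eta}$, and a vanishing fraction of that value when $\ln\tau\ge T^{-4-\eta}$.

---

The lattice thermal conductivity of icosahedral AlPdMn, measured by Chernikov, Bianchi and Ott [1], levels off between 25 and 55 K, later and higher than in a glass. Jagannathan [2] proposed an explanation with two ingredients. One is that most modes of a perfect quasicrystal spread anomalously, $r^2(t)=\tilde Dt^\alpha$ with $\alpha<2$. The other is a Rayleigh lifetime $\tau\propto\omega^{-4}$. Together they give

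$$\kappa(T)=\frac{\tilde D}{3}\int d\omega\,C(\omega)\,\tau(\omega)^{\alpha-1}.\tag{1}$$

The anomalous spreading was postulated, and so was its relevance on the time scale $\tau$. Here we examine both postulates in a microscopic icosahedral model.

The passage from $t^\alpha$ to $\tau^{\alpha-1}$ is understood [3,4], but the spreading law itself much less so. For tilings in two and three dimensions the evidence is numerical [5,6], or rests on counting Bragg resonances, as done by Kitaev [7] and, for the phonons of AlPdMn, by Kalugin *et al.* [8]. Proofs exist for the Fibonacci chain [9,10], and hence for separable products of chains, but they use transfer matrices. In the opposite direction, Benoit and Gloria [11] proved that long waves in a smooth Diophantine quasiperiodic medium remain ballistic up to any power of $1/\omega$, and suggested that they may remain so forever. Their hypothesis excludes atomic quasicrystals, whose density is discontinuous in the internal coordinate. We know of no earlier published proof that ballistic transport breaks down in an icosahedral structure.

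We first define the medium. Let $\varphi$ be the golden mean, $\mathcal O=\mathbb Z[\varphi]$, and $*$ the conjugation $\varphi\to-1/\varphi$. Then

$$|\lambda\lambda^*|\ge1\qquad(0\ne\lambda\in\mathcal O).\tag{2}$$

Let $e_1,\dots,e_6$ be the cyclic permutations of $(\pm1,\varphi,0)$, and $\mathbb M$ their integer span. The pairs $(y,y^*)$, $y\in\mathbb M$, form a lattice in $\mathbb R^6$. It is invariant under the icosahedral group and under the inflation $y\to\varphi^3y$, which shrinks $y^*$ by $\varphi^3$. The thirty unit vectors $n$ along twofold axes include the coordinate direction $\hat x_1$, and $n\cdot\mathbb M=\mathcal O$. The density is

$$\rho(x)=\rho_0+\sum_j\ \sum_{y\in\mathbb M,\ y^*-w\in\mathcal A_j}f_j(x-y),\tag{3}$$

and is assumed bounded below by a positive constant. There are finitely many profiles $f_j$, each smooth, radial and compactly supported, with mass $M_j$. Each atomic surface $\mathcal A_j$ is a bounded polyhedron, not necessarily convex, invariant under the conjugate icosahedral group. Its faces lie on planes $n^*\cdot\xi=h$ with $h\in\mathcal O$. Surfaces bounded by twofold planes are standard in structural models [12].

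We shall need the number

$$p=\sum_jM_j\sum_Fh_F^*\,|F|.\tag{4}$$

Here $F$ runs over the faces of $\mathcal A_j$ with outward normal $\hat x_1$, $|F|$ is the area, and $F$ lies in the plane $\xi_1=h_F$. It measures the mass dipole of a plane of phason flips. For identical atoms on the vertices of the Ammann–Kramer–Neri (AKN) tiling [13], the only surface is the triacontahedron $\sum_i[-\frac12,\frac12]e_i^*$. It has one such face, at $h_F=\varphi$, so $p\neq0$.

The displacement obeys $\rho\,\partial_t^2u=\Delta u$. We set the mean density, the sound velocity, $\hbar$ and $k_B$ equal to one. On $L^2(\rho\,dx)$ define

$$L=-\rho^{-1}\Delta,\qquad \Omega=\sqrt L,\qquad J=\tfrac i2[L,x]=-i\rho^{-1}\nabla .$$

The translates of $\rho$, for all $w$, fill a six-dimensional torus, and $\langle\cdot\rangle$ is the average over it. We write Tr for the trace per unit volume of translation-covariant operators [3], and $\|B\|_2^2=\mathrm{Tr}\,B^\dagger B$. The density of states $N$, the current measure $\mu$ and the velocity measure $m$ are

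$$N(da)=\mathrm{Tr}\,1_{da}(\Omega),\qquad \mu(da,db)=\sum_{l=1}^3\mathrm{Tr}\,[1_{da}(\Omega)J_l1_{db}(\Omega)J_l],\qquad m=\frac{4\mu}{(a+b)^2}.$$

The mean square displacement of the modes in the octave $I=[\omega,2\omega]$, and the Kubo conductivity in the relaxation-time approximation (compare [14]), are

$$r^2(\omega,t)=\frac1{N(I)}\int_{a\in I}\frac{4\sin^2\frac{(a-b)t}2}{(a-b)^2}\,dm,\qquad \kappa=\frac13\int \frac{c_V(a/T)\,\tau}{1+\tau^2(a-b)^2}\,dm,\tag{5}$$

with $c_V(x)=x^2e^x/(e^x-1)^2$. A law $r^2\propto t^\alpha$ turns (5) into (1), up to a constant factor. In a homogeneous medium $m=\delta(a-b)\,a^2\,da\,db/2\pi^2$, so that $r^2=t^2$ and $\kappa$ has the Debye value $\kappa_D=\frac13C_V\tau$, where $C_V$ is the Debye specific heat.

**Theorem 1.** *For the AKN medium and any $\eta>0$, $r^2(\omega,t)/t^2\to1$ as $\omega\to0$, uniformly for $0<t\le\omega^{-5+\eta}$.*

**Theorem 2.** *For any medium (3) with $p\ne0$ and any $0<\gamma<1$, there are $c,C,\omega_0>0$ such that, for $\omega<\omega_0$ and $t\ge1/\omega$,*

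$$r^2(\omega,t)\le Ct^2\left[(\omega t)^{\alpha(\omega)-2}+\omega^\gamma\right],\qquad \alpha(\omega)=2-\frac{c\,\omega^4}{\ln(1/\omega)}.\tag{6}$$

**Corollary.** *Let $\tau$ be independent of frequency, and let $T\to0$. For the AKN medium, $\kappa/\kappa_D\to1$ if $\tau\le T^{-5+\eta}$. For any medium with $p\neq0$, $\kappa/\kappa_D\to0$ if $\ln\tau\ge T^{-4-\eta}$, and $\limsup_{\tau\to\infty}\kappa/\kappa_D\le CT^\gamma$.*

Both proofs use *scaled units*, in which lengths and times are measured in units of $1/\omega$. Then $I=[1,2]$, and $\rho$ varies on the scale $\omega$ between fixed bounds. Constants never depend on $\omega$. Fix a smooth function $0\le\chi\le1$, equal to one on $[\frac14,9]$ and zero outside $[\frac18,10]$. In scaled units we write $\chi$ for $\chi(L)$, $P$ for the projection on $L\le10$, and $U_s(B)=e^{isL}Be^{-isL}$. Two elementary facts are needed.

The first is a bound on kernels, which are taken with respect to $\rho\,dx'$. If $(1+L)^2u$ is square integrable, then $u$ and $Lu$ lie in $H^2$. Hence $u$ and $\Delta u$ are bounded, and $u\in C^{1,\gamma}$. Consequently, whenever $(1+L)^2B(1+L)^2$ is bounded, the kernel $B(x,x')$ and its first derivatives are bounded and $\gamma$-Hölder by a constant times that norm. In particular $\mathrm{Tr}\,P\le C$. Since also $\|Ju\|^2\le C(u,Lu)$, we have in either system of units

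$$N([0,s])\le Cs^3,\qquad \mu(da\times\mathbb R_+)\le Ca^2N(da),\qquad m(da\times\mathbb R_+)\le CN(da).\tag{7}$$

The second is ordinary homogenization. The local averages of $\rho-1$ tend uniformly to zero in scaled units, so multiplication by $\rho-1$ tends to zero as a map $H^1\to H^{-1}$. Apply the resolvent identity to $(L-z)^{-1}\rho^{-1}=(-\Delta-z\rho)^{-1}$. For smooth compactly supported $h$ this gives

$$h(L)\rho^{-1}-h(-\Delta)\to0\tag{8}$$

in norm from $H^{-1}$ to $H^1$. The trace norms are bounded, so (8) also holds in $\|\cdot\|_2$, even after applying a gradient. Thus $N$ and $\mu$ converge to their homogeneous values. By (7), the part of $m(I\times\mathbb R_+)$ with $b>\Lambda$ is $O(\Lambda^{-2})$. Therefore $m(I\times\mathbb R_+)/N(I)\to1$, and all but $o(1)$ of this mass has $\frac12\le b\le3$.

We now treat the two regimes in turn, beginning with Theorem 1. We construct approximate Bloch waves away from resonant wave vectors, as Duerinckx, Gloria and Shirley [15] do for smooth potentials. Here the Bragg amplitudes are not summable. What helps is their smallness at small wave vector, a property of ideal windows known from the study of hyperuniformity [16]. Until the last step we use the original units, and $\lesssim$ ignores powers of $\ln(1/\omega)$.

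Let $(G,G')$ run over the reciprocal lattice, so that $G\cdot y+G'\cdot y^*\in2\pi\mathbb Z$. Write $\rho-1=S+S_{\rm tail}$, where $S$ contains the Fourier coefficients $S_G$ with $0<|G'|\le B=\omega^{-20}$. A shift of $w$ changes $\rho$, in squared $L^2$ norm, by a constant times the shift at most. Hence $\|S_{\rm tail}\|\le CB^{-1/2}=C\omega^{10}$.

The triacontahedron is a union of twenty parallelepipeds, each spanned by three of the $e_i^*$. Put $u_i=G\cdot e_i$ and $u_i'=G'\cdot e_i^*$. Then

$$|S_G|\le C|\hat f(G)|\sum_{\rm triples}\ \prod_{i\in\rm triple}s_i,\qquad s_i=\left|\frac{\sin(u_i'/2)}{u_i'/2}\right|\le\min\left(1,\frac2{|u_i'|},\frac{|u_i|}{|u_i'|}\right).$$

The last bound holds because $u_i+u_i'\in2\pi\mathbb Z$, and $s_i=1$ when $u_i=0$. Any three of the $u_i$ determine $G$. Each pair $(u_i,u_i')$ is a fixed multiple of some $(\lambda,\lambda^*)$ with $\lambda\in\mathcal O$. So by (2), when $u_i$ ranges over an interval of length $\epsilon\le1$, the values $u_i'$ are at least $c/\epsilon$ apart.

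The sum of $s_i$ over any such interval is therefore $\lesssim1$. It is $\lesssim\epsilon$ if restricted to $|u_i'|\ge c/\epsilon$, and the sum over $0<|u_i|\le\epsilon$ is $\lesssim\epsilon^2$. Multiplying three such sums, and using the rapid decay of $\hat f$, we obtain

$$\sum_{|G|\le\epsilon}|S_G|\lesssim\epsilon^2,\qquad \sum_G|S_G|\,(1+|G|^{-2})\lesssim1,\qquad \sum_{|G-G_0|\le\epsilon,\ |G'|\ge c/\epsilon}|S_G|\lesssim\epsilon,\tag{9}$$

the last for every $G_0$.

On $e^{ik\cdot x}$ times a function on the torus, $L$ acts as $\rho^{-1}K^2$, where $K$ multiplies the Fourier coefficient at $G$ by $k+G$. Take $k$ in the shell $\omega/4\le|k|\le4\omega$. Let $\Gamma$ multiply the coefficient at $G\ne0$ by $k^2/d_G$, with $d_G=2k\cdot G+G^2$, and annihilate constants. Superscripts $<$ and $>$ denote the parts with $|G|\le10\omega$ and $|G|>10\omega$. Set

$$\psi=1+\psi_1+\psi_2,\qquad\psi_1=\Gamma S,\qquad\psi_2=\Gamma(S\psi_1^>).$$

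Write $|\cdot|_1$ for the sum of the moduli of the Fourier coefficients. For $|G|>10\omega$, $d_G$ is comparable to $G^2$. So (9) gives $|\psi_1^>|_1\lesssim\omega^2$ and $|S\psi_1^>|_1\lesssim\omega^2$.

For the remaining terms, discard every $k$ with $|d_G|<\omega^{100}$ for some $0<|G|\le10\omega$, $|G'|\le2B$. There are $O(B^3)$ such $G$, all with $|G|\ge c/B$, so the discarded fraction of the shell tends to zero. Since $d_G$ is affine in $k$, the average of $k^2/|d_G|$ over the rest is $\lesssim\omega/|G|$. By (9), the average of $|\psi_1^<|_1$ is then $\lesssim\omega^2$.

The coefficient of $S\psi_1^>$ at $G$ is bounded, independently of $k$, by

$$C\omega^2\sum_{G_1+G_2=G,\ |G_1|>10\omega}|S_{G_1}||S_{G_2}|\,|G_1|^{-2}.$$

If $0<|G|\le\epsilon\le10\omega$, then $|G'|\ge c/\epsilon$, so one of $|G_1'|$, $|G_2'|$ exceeds $c/2\epsilon$. Sum over that vector with the third bound in (9), and over the other with the second, using $|G_2|\le2|G_1|$ where needed. The total over $0<|G|\le\epsilon$ is $\lesssim\omega^2\epsilon$, so the average of $|\psi_2^<|_1$ is $\lesssim\omega^3$. By Markov's inequality,

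$$|\psi-1|_1\lesssim\omega^2$$

for a set of *good* $k$ filling all but $o(1)$ of the shell.

The number $z=\langle S\psi_1^>\rangle$ is real and $\lesssim\omega^2$ in modulus. With $E=k^2(1-z)$, direct substitution gives

$$(K^2-E\rho)\psi=-k^2\left[S\psi_1^<+S\psi_2-z(\rho\psi-1)+S_{\rm tail}\psi\right].\tag{10}$$

The operator $(1+K^2/\omega^2)P$ is bounded. By duality,

$$\|P\rho^{-1}u\|\le C\|(1+K^2/\omega^2)^{-1}u\|\le C\sum_G\nu_G|u_G|,\qquad \nu_G=\frac{\omega^2}{\omega^2+G^2}.$$

Now $\nu_{G_1+G_2}\le2\nu_{G_1}/\nu_{G_2}$, and $\sum_G\nu_G|S_G|\lesssim\omega^2$ by (9). Hence

$$\|P\rho^{-1}Su\|\lesssim\sum_G(\omega^2+G^2)|u_G|.$$

This is $\lesssim\omega^4$ for $u=\psi_1^<$ and for $u=\psi_2$, and $\lesssim\omega^2$ for $u=1$. After applying $P\rho^{-1}$, every term in the bracket of (10) is thus $\lesssim\omega^4$. In scaled units,

$$\|P(L-E)\psi\|\lesssim\omega^4.\tag{11}$$

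We stay in scaled units and put $\mathcal J=\chi J_l\chi$. By (8), $\mathcal J-\chi(-\Delta)^2(-i\partial_l)\rho\to0$ in norm. Together with (9), this gives $\mathcal J\psi=\chi(k^2)^2k_lP\psi+o(1)$. Let $A=U_s(\mathcal J)-\mathcal J$ with $|s|\le s_0=\omega^{-4+\eta/2}$. By (11), $Pe^{\pm isL}\psi=e^{\pm isE}P\psi+o(1)$. Hence $A\psi=o(1)$, and therefore $A1=o(1)$, uniformly in $s$ and in good $k$.

Let $\Pi$ be the Fourier projection on good wave vectors. The quantity $\|A\Pi\|_2^2$ is comparable to $\int_{\rm good}\|A1\|^2dk$, so it tends to zero. Choose a smooth $\tilde\chi$ equal to one on the support of $\chi$ and supported inside $(\frac1{16},16)$. Then $A=A\tilde\chi(L)$, and $\|(1-\Pi)\tilde\chi(L)\|_2\to0$ by (8). It follows that

$$\sum_l\|A\|_2^2=\int\chi(a^2)^2\chi(b^2)^2\left|e^{is(a^2-b^2)}-1\right|^2d\mu\to0 .$$

Averaging over $0\le s\le s_0$, and returning to the original units, we find

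$$m\{a\in I,\ |a-b|>2\omega^{5-\eta/2}\}=o(\omega^3).\tag{12}$$

Since $m(I\times\mathbb R_+)/N(I)\to1$, inserting (12) in (5) proves Theorem 1.

We turn to Theorem 2. On every length scale the structure contains large balls that are mirror symmetric except for one plane of phason flips, like the singular Penrose tilings of de Bruijn [17]. Each such plane reflects a little sound, and it cannot do so on infinitely many scales without exhausting the ballistic weight. That ballistic motion forbids reflection is the principle behind Kotani's theorem for chains with finitely many site energies [18]. We implement it with a commutator identity, which needs no transfer matrices.

We first locate the balls, working in the original units with a large radius $R'$. Fix a nonempty open set $Q$ of vectors $\xi$ such that

$$|\xi|<\tfrac18,\qquad\xi_1>0,\qquad|n^*\cdot\xi|>2\xi_1\quad\text{for all }n\ne\pm\hat x_1 .$$

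Call $o\in\mathbb M$ a *centre* if $\xi_o=o^*-w\in Q/R'$. The centres have density proportional to $R'^{-3}$, and by (2) they are at least $4R'$ apart.

Put the origin at a centre, and let $\sigma$ be the mirror $x_1\to-x_1$. An atom of type $j$ sits at $y$ in $\rho$ if $y^*+\xi_o\in\mathcal A_j$. It sits there in $\rho\circ\sigma$ if $y^*+\sigma\xi_o\in\mathcal A_j$. Suppose $|y|\le2R'$, and that the segment joining these two points meets a face plane $n^*\cdot\xi=h$. Then $\lambda=n\cdot y-h^*$ has $|\lambda|\le3R'$ and $|\lambda^*|<1/(8R')$, so $\lambda=0$ by (2). Thus $y^*$ lies on that plane, and the definition of $Q$ forces $n=\pm\hat x_1$. For $|x|\le R'$ we conclude that

$$W(x):=\rho(x)-\rho(\sigma x)=-\sum_{j,F}\ \sum_{y_1=h_F^*,\ (y^*+\xi_o)_\perp\in F}\left[f_j(x-y)-f_j(\sigma x-y)\right].\tag{13}$$

Here $\perp$ denotes coordinates 2 and 3, and $F$ is as in (4). So $W$ is bounded, odd in $x_1$, and confined to a layer of atomic thickness.

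Let $q(x_\perp)=\int x_1W\,dx_1$, extended to the whole plane by (13). For each $F$, the pairs $(y_\perp,y^*_\perp)$ with $y_1=h_F^*$ form a coset of one inflation-invariant lattice in $\mathbb R^4$, of cell volume $v_4$. Hence $q$ has mean $\bar q=-2p/v_4\neq0$. Moreover, if $u$ is supported in a disc of radius $R'$ and has Hölder constant $[u]_\gamma$, then

$$\left|\int(q-\bar q)\,u\,dx_\perp\right|\le CR'^2[u]_\gamma .\tag{14}$$

To see this, fix $\gamma<\gamma'<1$ and first take $u$ to be a nonnegative bump of unit height and width $\lambda\geq1$. Enclose the indicator function of $F$ between two smooth functions that vary on the scale $\lambda^{-\gamma'}$ and whose integrals differ by $O(\lambda^{-\gamma'})$. After an inflation, the summand is smooth on the scale $\lambda^{(1-\gamma')/2}$ in all four directions. Poisson summation then replaces the sum by the integral, with an error smaller than any power of $1/\lambda$. The total error is $O(\lambda^{-\gamma'})$ per unit area. A general $u$ is a combination of such bumps, with dyadic widths $\lambda\le R'$ and heights $C\lambda^\gamma[u]_\gamma$, plus a remainder bounded by $C[u]_\gamma$. The sum over $\lambda$ converges, which proves (14).

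A similar estimate holds in the bulk. Let a bounded function of $x$ be determined by the density within a distance $\lambda_1\ge1$ of $x$. Then, for every ball of radius $\lambda_2\ge\lambda_1$,

$$\text{ball average}-\text{mean}=O\big(\sqrt{\lambda_1/\lambda_2}\big).\tag{15}$$

Indeed, put $\lambda=\sqrt{\lambda_1\lambda_2}$. By inflation, any two points of the torus are related by a translation of size $C\lambda$ and a change of $w$ of size $C/\lambda$. The translation changes the ball average by $O(\lambda/\lambda_2)$. By (2), the change of $w$ alters $\rho$ only near finitely many families of parallel planes, with spacing at least $c\lambda$ in each family. It therefore changes the average by $O(\lambda_1/\lambda)$, and (15) follows.

From now on we use scaled units. Let $\mathbb E$ be the Gaussian average over $s$ with $\mathbb E\,e^{isx}=e^{-x^2}$. For $\ell\ge1$ define

$$Z_{\ell,l}=\mathbb E\,U_{\ell s}(\chi J_l\chi),\qquad Y_\ell=\chi Z_{\ell,1}\chi,\qquad D(\ell)=\int\chi(a^2)^2\chi(b^2)^2e^{-\ell^2(a^2-b^2)^2}d\mu .$$

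The decreasing function $D(\ell)$ is the ballistic weight that survives at time $\ell$. We have $\|Z_{\ell,l}\|\le C$, and integration by parts in $s$ gives $\|[L,Z_{\ell,l}]\|\le C/\ell$. The three axes are equivalent by symmetry, so for $\ell'\ge\ell$ the spectral representation gives

$$\|Z_{\ell,l}\|_2^2\le D(\ell),\qquad\|Z_{\ell,l}-Z_{\ell',l}\|_2^2\le D(\ell)-D(\ell'),\qquad\mathrm{Tr}(J_1LY_\ell)\ge D(\ell)/24.\tag{16}$$

The operators $Y_\ell$ and $LY_\ell$ are almost local. Each is an average of products $h(\Omega)J_1\tilde h(\Omega)$, with $h,\tilde h$ even, of fixed compact support, and with derivatives $O(1+\ell|s|)$. Convolve $h$ and $\tilde h$ with an even Schwartz function of width $C/\lambda_1$ whose Fourier transform has compact support. Since $\cos(r\Omega)$ propagates at finite speed, the new kernel has range $\lambda_1$ and depends only on the density within that range. By the kernel bound, it differs from the old one by $O(\ell/\lambda_1)$, and so do its first derivatives.

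Now choose the scales

$$\delta=\omega^3,\qquad\ell_n=\delta^{-6n},\qquad R=\delta^{-5}\ell_n\qquad(n\ge1).$$

Abbreviate $D_n=D(\ell_n)$, $Y=Y_{\ell_n}$, $Y'=Y_{\ell_{n+1}}$, and

$$\Theta=\sqrt{D_{n-1}(D_n-D_{n+1})}.$$

On the scale $R$, the operator $Y$ is local and $Y'$ is conserved, both up to errors $O(\delta)$. Their difference is controlled by the following estimate. If $B$ is $Y'-Y$ or $L(Y'-Y)$, and $b$ is a covariant operator with $\|b\|\le C$ and $\|P[L,b]\|\le\beta=C/(\delta R)$, then

$$|\mathrm{Tr}(B\,b\,J_l)|\le C(\Theta+\delta).\tag{17}$$

To prove it, write $B=\chi\tilde B\chi$, where $\tilde B$ is $Z_{\ell_{n+1},1}-Z_{\ell_n,1}$ or $L$ times this. Because $\tilde B=P\tilde BP$ and $\mathrm{Tr}\,P\le C$, errors that are small in operator norm are small under the trace. Duhamel's formula gives

$$\|P(U_s(b)-b)\|\le\beta|s|,\qquad\|P[\chi,b]\|\le C\beta,\qquad\|U_s(\tilde B)-\tilde B\|\le C|s|/\ell_n .$$

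The trace is invariant under $U_s$, so

$$\mathrm{Tr}(BbJ_l)=\mathrm{Tr}\big(\tilde B\,b\,U_s(\chi J_l\chi)\big)+O\big(\beta+\beta|s|+|s|/\ell_n\big).$$

Replace $s$ by $\ell_{n-1}s$ and apply $\mathbb E$. The right side becomes $\mathrm{Tr}(\tilde B\,b\,Z_{\ell_{n-1},l})+O(\delta)$. The Schwarz inequality and (16) give (17).

Take the centres belonging to $R'=R/\omega$. Around each, place a copy of a fixed smooth, nonnegative, nonzero radial bump, dilated to radius $R$. Let $\zeta$ be the sum of these bumps, and $g=R\nabla\zeta$. In each ball, $x_1$, $\sigma$ and $W$ refer to its own centre.

Split $g=g'+g''$, where $g''$ is supported in $|x_1|\le2\delta R$, while $g'$ vanishes for $|x_1|\le\delta R$ and varies on the scale $\delta R$. By the kernel bound, $g''$ contributes $O(\delta)$ to each expression below. A subscript $+$ denotes restriction to the half-balls $x_1>0$. Since $W=0$ on the support of $g'$, the operators $b=g'_{+,l}$ and $b=g'_l\sigma$ satisfy the hypotheses of (17).

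An operator $V$ carries the current density

$$j_V(x)=\frac1{2i}(\nabla_x-\nabla_{x'})V(x,x')\Big|_{x'=x},\qquad\nabla\cdot j_V=\frac i2\,\rho(x)\,[L,V](x,x).$$

Let $\Phi$ be $R$ times the flux of $\zeta j_{LY'}$ through the mirror discs, per unit volume of the medium. We bound $\Phi$ from below and from above.

For the lower bound, note that $\nabla\cdot j_{LY'}=O(1/\ell_{n+1})$. The divergence theorem in the half-balls gives

$$\Phi=-\langle g'_+\cdot j_{LY'}\rangle+O(\delta).$$

Split $LY'=LY+B$. Integration by parts gives $\langle g'_+\cdot j_B\rangle=\mathrm{Tr}(B\,g'_+\cdot J)+O(1/(\delta R))$, which is $O(\Theta+\delta)$ by (17).

For $LY$, use the local approximation with $\lambda_1=\ell_n/\delta$, and then (15) with $\lambda_2=\ell_n/\delta^3$. The field $g_+'$ changes by $O(\delta)$ over the distance $\lambda_2$. Hence

$$\langle g'_+\cdot j_{LY}\rangle=\langle g_+\rangle\cdot\langle j_{LY}\rangle+O(\delta).$$

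Here $\langle g_+\rangle=-c_1\hat x_1$, with $c_1>0$ independent of $R$ and $\omega$, and $\hat x_1\cdot\langle j_{LY}\rangle=\mathrm{Tr}(J_1LY)$. By (16),

$$D_n\le C(|\Phi|+\Theta+\delta).\tag{18}$$

For the upper bound we use the mirror. Because $\sigma$ commutes with $\Delta$,

$$[L,\zeta\sigma]=-2i(\nabla\zeta\cdot J)\sigma-\rho^{-1}(\Delta\zeta)\sigma-\rho^{-1}W\zeta\sigma L.\tag{19}$$

Multiply by $RY'$ and take the trace. The left side is $-R\,\mathrm{Tr}([L,Y']\zeta\sigma)=O(\delta)$. The term containing $\Delta\zeta$ is $O(1/R)$.

In the first term on the right, replace $g$ by $g'$ and split $Y'=Y+(Y'-Y)$. The part with $Y$ involves the kernel at points $x$ and $\sigma x$ more than $\lambda_1$ apart, so it is $O(\delta)$. In the other part $(g'\cdot J)\sigma=\sum_l\pm g'_l\sigma J_l$, so (17) bounds it by $C(\Theta+\delta)$.

The last term of (19) gives $-R\langle W(x)\zeta(x)V(\sigma x,x)\rangle$, with $V=LY'$. In scaled units $W$ is confined to $|x_1|\le C\omega$. With $x^0=(0,x_\perp)$, the kernel bound gives

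$$V(\sigma x,x)=V(x^0,x^0)-2ix_1\,\hat x_1\cdot j_V(x^0)+O(|x_1|^{1+\gamma}).$$

The first term drops out, since $W$ is odd and $\zeta$ is even. The remainder contributes $O(\omega^{2+\gamma})$ per unit area. In the middle term, the integral over $x_1$ produces the dipole density $\omega^2q(x_\perp/\omega)$. The function $\zeta j_V$ has Hölder constant $O(\omega^\gamma)$ in the original units, so (14) replaces $q$ by $\bar q$ with the same error. Thus

$$R\langle W\zeta\,V(\sigma x,x)\rangle=-2i\omega^2\bar q\,\Phi+O(\omega^{2+\gamma}).$$

Since $\bar q\ne0$, we have shown that $\omega^2|\Phi|\le C(\omega^{2+\gamma}+\Theta+\delta)$. Combining this with (18),

$$D_n\le C_1\omega^\gamma+C_1\omega^{-2}\sqrt{D_{n-1}(D_n-D_{n+1})}.\tag{20}$$

This inequality forces decay. If $D_n>2C_1\omega^\gamma$ and $D_n>D_{n-1}/2$, it gives $D_n-D_{n+1}\ge\omega^4D_{n-1}/(16C_1^2)$. Since $D$ decreases, in every case

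$$D_{n+1}\le\max\{2C_1\omega^\gamma,\ (1-c\omega^4)D_{n-1}\}.$$

With $D_0\le C$ and $\ell_n=\omega^{-18n}$, iteration yields

$$D(\ell)\le C\ell^{-c\omega^4/\ln(1/\omega)}+C\omega^\gamma\qquad(\ell\ge1).\tag{21}$$

Finally, let $t\ge1$. The pairs with $a\in[1,2]$ and $|a-b|\le\frac12t^{-1/2}$ have $m$-mass at most $CD(\sqrt t)$, and so contribute at most $Ct^2D(\sqrt t)$ to $r^2$. By (7), the other pairs contribute at most $Ct$. Restoring the units proves Theorem 2.

The Corollary follows quickly. By (7), frequencies below $\epsilon T$ or above $T/\epsilon$ contribute a fraction of $\kappa_D$ that vanishes with $\epsilon$, uniformly in $\tau$. Between these limits, if $\tau\le T^{-5+\eta}$, then (12) lets us replace $1+\tau^2(a-b)^2$ by one in (5), and $m$ by its homogeneous limit. This gives $\kappa/\kappa_D\to1$.

For long lifetimes, split the pairs as above, with $\tau$ in place of $t$. Apart from the factor $c_V$, the octave at $\omega$ contributes at most

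$$C\omega^3\tau\left[(\omega\tau)^{\alpha(\omega)-2}+\omega^\gamma\right].\tag{22}$$

For $\omega$ of order $T$ and $\ln\tau\ge T^{-4-\eta}$, the bracket tends to zero. Letting $\tau\to\infty$ first and summing over octaves gives the bound $CT^\gamma$, since frequencies above $\omega_0$ contribute exponentially little.

These results separate the two postulates behind (1). The picture of Ref. [2], in which most modes of the perfect solid do not propagate ballistically, is confirmed. By (6), the mean square asymptotic velocity of long waves is $O(\omega^\gamma)$, although their sound velocity is one. The first term of (22) has the form of (1), with an exponent that now follows from the structure. In particular, the limits of low frequency and long lifetime do not commute.

On the Rayleigh time scale, however, this behaviour has not begun. For $\tau\propto\omega^{-4}$, estimate (12) shows that each low octave of the AKN medium conducts asymptotically as in a homogeneous solid. The factor $\omega^{-4(\alpha-1)}$ of Ref. [2] must there be replaced by $\omega^{-4}$. Likewise, by (8), the low-frequency spectral dimension is 3 rather than $3\alpha/2$.

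In conclusion, we state the limits of the argument. The model is scalar and harmonic, its stiffness is uniform, and the lifetime is imposed from outside. The results are asymptotic at low temperature and do not describe the plateau at 25–55 K. Equation (6) is an upper bound and retains the term $\omega^\gamma$, so a small ballistic remainder at fixed frequency is not excluded. We do not claim that $\alpha(\omega)$ is sharp: resonance counting [7,8] suggests that $2-\alpha$ is of order $\omega^2$. The true crossover time lies between $\omega^{-5+\eta}$ and $\exp(\omega^{-4-\eta})$, and locating it remains open.
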